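\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\begin{document}
\title{A Polynomial-Time Approximation Scheme for\\ Concave Cost Single-Sink Network Design in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time approximation scheme for single-sink buy-at-bulk network design in planar graphs, with arbitrary demands and an arbitrary nondecreasing concave cost function. To our knowledge, the best previous polynomial-time guarantees were the large constants known for general graphs. We replace the cost function by its tangents, reduce their number to a constant, and eliminate them by induction, using a dynamic program over dual variables instead of flows.

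As consequences for planar graphs, we obtain an approximation scheme for the uniform cost-distance Steiner tree problem, where the best previous ratio was 2.041, and a $(2+\epsilon)$-approximation algorithm for single-sink buy-at-bulk with capacitated cables.
\end{abstract}

\section{Introduction}
We develop a polynomial-time approximation scheme for concave cost single-sink network design in planar graphs. In this problem, every vertex sends its demand to a common sink. Carrying $\xi$ units over an edge of length $\ell$ costs $\ell\phi(\xi)$, where the nondecreasing concave function $\phi$ is part of the input. Special cases include Steiner tree, single-sink rent-or-buy, uniform cost-distance, and networks with power costs $\xi^\alpha$.

Our starting point is an idea of Magnanti and Stratila \cite{MS12}. A concave function is the lower envelope of its tangents, and each tangent is a fixed charge plus a per-unit cost. A concave cost problem is therefore a fixed-charge problem with infinitely many options, which can be handled implicitly through a few dual variables. They use this idea for facility location and inventory problems. In planar network design, a single horizontal tangent gives the Steiner tree problem. Its approximation scheme \cite{BKM09} finds a short subgraph containing a near-optimal solution, and contracts a small part of it to obtain bounded treewidth. Three obstacles arise with other tangents.

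First, the contracted edges must be paid for afterwards. This is cheap when all edges have similar costs per unit length. With a concave function, these costs can differ by an arbitrary factor.

Second, paying a fixed charge does not make an edge free, since a per-unit cost remains. A solution of the contracted problem may send much flow over a long distance at no charge.

Third, light flows approach the heavy part of the network from all distance scales. Separators that account for them have logarithmically many vertices, and recording a flow value at each one takes quasi-polynomial time.

We address the first obstacle by induction on the number of tangents, and the second by contracting with respect to reduced costs. For the third, we record at each vertex the per-unit cost of reaching the sink, which is a dual variable of the fixed-charge problem. Unlike flows, these values change slowly, and a constant number of bits per distance scale is enough.

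\subsection{Literature Review}
\subsubsection{Single-Sink Buy-at-Bulk}
In the \emph{capacitated cable} model of Salman et al.\ \cite{SCRS97}, capacity is bought in copies of given cable types. This model and the concave model agree to within a factor of 2. Guha et al.\ \cite{GMM01} gave the first constant-factor algorithm for a single sink in general graphs. The constant was lowered by Talwar \cite{Tal02}, Gupta et al.\ \cite{GKR03}, and Grandoni and Italiano \cite{GI06}. Grandoni and Rothvo{\ss} \cite{GR10} obtained 20.41 for splittable demands and 40.82 for unsplittable demands. Goel and Post \cite{GP12} found one tree that is a constant-factor approximation for all concave functions at once.

In general graphs there is no approximation scheme unless $\mathrm{P}=\mathrm{NP}$, because Steiner tree is a special case. In planar graphs Steiner tree remains strongly NP-hard \cite{GJ77}, which excludes a fully polynomial scheme under the same assumption.

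\subsubsection{Cost-Distance Steiner Trees}
The \emph{uniform cost-distance} problem \cite{MMP08} asks for a rooted Steiner tree that minimizes its length plus a weighted sum of the distances from the terminals to the root. The cable-trench problem is the case of equal weights. Foos et al.\ \cite{FHS23} gave a 2.05-approximation algorithm. Recently, Perner \cite{Per26} obtained 2.041, and 1.698 when every vertex is a terminal. We know of no better ratios for planar graphs.

\subsubsection{Approximation Schemes}
Klein \cite{Kle06,Kle08} developed the spanner and contraction framework for planar graphs. It yields schemes for Steiner tree \cite{BKM09} and Steiner forest \cite{BHM11}, where the cost of an edge does not depend on its load. Cohen-Addad et al.\ \cite{CLPP23} embed planar metrics into graphs of polylogarithmic treewidth with expected distortion $1+\epsilon$. This applies to load-dependent costs, but the resulting dynamic programs take quasi-polynomial time.

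For buy-at-bulk costs, Czumaj et al.\ \cite{CCG11} gave quasi-polynomial schemes for geometric instances with polynomial total demand. Nematollahi and Vaz \cite{NV26} gave a scheme for buy-at-bulk facility location on trees. Chekuri and Jain \cite{CJ26} obtained polylogarithmic ratios in planar digraphs.

\subsection{Our Contribution}
In Section \ref{sect:few}, we treat cost functions with a fixed number of tangents. Section \ref{sect:techn} sets up the induction, Section \ref{sect:single} solves the problem within one cell, and Section \ref{sect:divide} divides the graph into cells. In Section \ref{sect:multi}, we coordinate the cells through their dual variables.

In Section \ref{sect:general}, we pass to general concave functions and obtain our main result, Theorem \ref{th:main}: a deterministic $(1+\epsilon)$-approximation algorithm for planar graphs that runs in polynomial time for every fixed $\epsilon>0$. The degree of the polynomial grows very quickly with $1/\epsilon$. In Section \ref{sect:appl}, we derive the results for cost-distance trees and capacitated cables.

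Several ingredients are adapted from earlier work. The first stage of Lemma \ref{lm:bricks} is Klein's strip decomposition \cite{Kle06}, and the second is a variant of the columns in \cite{Kle06,BKM09}. The cells resemble the random partitions used for 0-extension and Lipschitz extension \cite{CKR04,LN05}. Arora et al.\ \cite{ARR98} used slowly changing distance labels to shrink a dynamic program. The shortcuts in Lemma \ref{lm:convert} follow \cite{KRY95}. Section \ref{sect:general} uses geometrically spaced tangents as in \cite{GMM01,GP12}, and demand aggregation as in \cite{GKR03}.

\section{Costs with a Fixed Number of Tangents}
\label{sect:few}
We are given a connected undirected planar graph $G$ with $n$ vertices, lengths $\ell\ge0$, a sink $o$, and demands $w_v\ge0$ with total $W>0$. Vertices with positive demand are \emph{terminals}. The function $\phi:\mathbb{R}_+\to\mathbb{R}_+$ is concave and nondecreasing with $\phi(0)=0$. It is therefore subadditive, and $\phi(\xi)/\xi$ is nonincreasing. All data are rational, and $\phi$ is given by a polynomial-time value oracle. With two arcs for each edge, the problem is
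\begin{subequations}
\label{mp}
\begin{align}
\min\ &\sum_{(v,v')}\ell_{vv'}\,\phi(x_{vv'}),\\
\text{s.t.}\ &\sum_{v'}(x_{vv'}-x_{v'v})=w_v, &&v\ne o,\\
&x\ge0.
\end{align}
\end{subequations}
We write $d$ for shortest path distance, and $|M|$ for the number of edges of a graph or path $M$. We use three published results.

\begin{theorem}[\cite{SK04}]
\label{th:rob}
Given a graph with edge lengths, a root, and weights $\omega_v\ge0$, one can find in polynomial time a tree $T$ containing the root that minimizes $\ell(T)+\sum_v\omega_vd(v,T)$ to within a constant factor.
\end{theorem}

\begin{theorem}[\cite{Kle08}]
\label{th:klein}
Given a planar graph $M$ and an integer $K\ge1$, one can find in polynomial time at most $|M|/K$ edges whose contraction leaves a graph of treewidth $O(K)$.
\end{theorem}

The \emph{medial graph} of a plane graph has a vertex for each edge, and an edge for each occurrence of two edges consecutively around a face.

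\begin{theorem}[\cite{ST94}]
\label{th:medial}
For a connected plane graph with at least two edges, the carving-width of the medial graph is twice the branch-width of the graph.
\end{theorem}

In particular, if the graph has treewidth $O(K)$, so does its medial graph. This consequence also holds with loops and parallel edges, as can be seen by subdividing every edge twice.

\subsection{The Technique}
\label{sect:techn}
We begin with a standard use of tangents.

\begin{lemma}
\label{lm:forest}
Consider a single-sink flow in a directed graph whose arc costs are concave, nondecreasing, and zero at zero. There is a flow of no greater cost whose support is a tree directed toward the sink. For explicit piecewise-linear costs, it can be found in polynomial time.
\end{lemma}
\begin{proof}
On each used arc, replace the cost by a tangent at the current flow. Its intercept and slope are nonnegative. Reroute all demand along a shortest path tree of the used arcs, with the slopes as lengths. This does not increase the cost under the tangents, which bounds the true cost from above.
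\end{proof}

The induction needs a slightly more general problem. A \emph{priced instance} consists of a connected planar graph with unit edge lengths, demands, at most $\kappa$ vertices called \emph{exits}, a price $\pi(z)$ for each exit $z$, and a cost function
\[
\phi(\xi)=\min\{f_p+s_p\xi:1\le p\le m\},\qquad f_1=0,\quad f_p,s_p\ge0 .
\]
We call the indices $p$ \emph{types}. A flow sends all demand to the exits. Its \emph{transport cost} is $\sum_e\phi(x_e)$, and its \emph{cost} also includes $\pi(z)$ for each unit that leaves at $z$. Lemma \ref{lm:forest} applies, with the exits modeled as arcs to a new sink. Let $D$ be the diameter of the graph, and let
\[
Z=(\text{minimum transport cost of a flow})+D\phi(W).
\]

In fixed-charge form, a solution is a \emph{network} of links. A \emph{link} of type $p$ from $v$ to $v'$ is laid along a shortest path. It has fixed charge $f_pd(v,v')$ and per-unit \emph{toll} $s_pd(v,v')$. The \emph{value} of a network is the sum of its fixed charges plus, for each unit of demand, the least total of tolls and price at which that unit can leave. A network gives a flow whose cost is at most its value. Conversely, a flow gives a network when each used edge receives the smallest type that is optimal for its load.

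The rest of Section \ref{sect:few} proves the following statement by induction on $m$.
\begin{quote}
$\mathcal P(m)$: For all fixed $\kappa$ and $\epsilon>0$, a deterministic polynomial-time algorithm finds a flow of cost at most $\OPT+\epsilon Z$ in priced instances with at most $m$ types.
\end{quote}
Shortest paths prove $\mathcal P(1)$. Assume $\mathcal P(m-1)$, and fix an instance on a plane graph $G$ with $D\ge1$. We discard the types that are not needed on $(0,W]$, and may assume that $m\ge2$ types remain. Then $0=f_1<\dots<f_m$, $s_1>\dots>s_m$, and $\phi(W)=f_m+s_mW$. We shift the prices so that the smallest is zero. Forwarding all flow to the cheapest exit shows that
\begin{equation}
\label{eq:Z}
\OPT\le\kappa Z,\qquad\text{and also}\qquad f_mD+s_mWD\le Z .
\end{equation}

In this section, constants hidden in $O(\cdot)$ depend only on $\kappa$. Let $\eta\le1/8$ be the reciprocal of an integer. We will achieve error $O(\eta)Z$, using the constants
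\[
\Lambda=3^{1/\eta},\qquad \theta=\eta/\Lambda^2,\qquad \gamma=\eta^2/\Lambda^4,\qquad K=\gamma^{-m-2}.
\]
Let $t\ge2$ be the largest index with $f_{t-1}\le\gamma f_t$. It exists because $f_1=0$, and it satisfies $f_m\le\gamma^{-m}f_t$. Types below $t$ are \emph{low}, and the others are \emph{high}. Define
\[
f^-=f_{t-1},\quad s^-=s_{t-1},\quad y=\frac{\eta f_t}{s^-},\quad
\phi^-(\xi)=\min_{p<t}\{f_p+s_p\xi\},\quad \phi^0(\xi)=\min\{s^-\xi,\phi(\xi)\}.
\]
Thus $\phi^-$ uses only the low types, and $\phi^0$ waives the fixed charge of type $t-1$. We have
\begin{equation}
\label{eq:y}
s^-\xi\le\phi^-(\xi),\qquad f^-\le\theta s^-y,\qquad f^-+s^-y\le2\eta f_t .
\end{equation}

The next lemma says that a small flow gains little by sharing an edge with another flow, once that fixed charge is waived.

\begin{lemma}
\label{lm:split}
If $0\le a\le y$ and $b\ge0$, then $\phi(a)+\phi^0(b)\le(1+2\eta)\phi(a+b)$.
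\end{lemma}
\begin{proof}
If a low type $p$ is optimal for $a+b$, then $\phi(a)\le f_p+s_pa$ and $\phi^0(b)\le s_pb$. Otherwise $\phi(a+b)\ge f_t$. Then $\phi(a)\le2\eta\phi(a+b)$ by \eqref{eq:y}, and $\phi^0(b)\le\phi(a+b)$.
\end{proof}

\subsection{Analysis of a Single Cell}
\label{sect:single}
A \emph{local problem} consists of a connected planar graph $H$ with unit lengths and diameter at most $\Delta$, demands of total $w$, at most $500\Lambda^2$ exits called \emph{portals}, prices $\pi$, and a subset $\Pi$ of the portals. The types are those fixed above. A network is \emph{feasible} if every terminal can reach a portal, and every $z\in\Pi$ has a path to a portal $z'$ with
\begin{equation}
\label{eq:support}
(\text{toll of the path})+\pi(z')<\pi(z).
\end{equation}

A \emph{monotone forest} $F$ is a forest of typed edges that contains the terminals and $\Pi$, and is directed toward roots that are portals. We require that types do not decrease toward the roots, and that each $z\in\Pi$ satisfies \eqref{eq:support} with its root. Let $\val(F)$ be the value of $F$ when every terminal leaves at its root, and let $\tau(F)$ be this value without the prices.

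\begin{lemma}
\label{lm:local}
There is a deterministic polynomial-time algorithm that returns a feasible network or reports failure. For every monotone forest $F$, it returns a network of value at most
\[
\val(F)+O(\eta)\tau(F)+O(\theta)\Delta\phi^-(w)+2|\Pi|f^-\Delta .
\]
\end{lemma}
\begin{proof}
\emph{Case 1: $w\le Ky$.} In this case we allow any constant number of portals. A \emph{trunk} is a set of at most $2m(|\Pi|+K)$ links that satisfies \eqref{eq:support} for all $z\in\Pi$. We try all trunks. For each one, the exits are the portals and those ends of links that can reach a portal in the trunk. Each exit is priced at its cheapest total of tolls and price. We route the demands to these exits by $\mathcal P(m-1)$, with cost function $\phi^-$ and accuracy $\theta$. We return the best network found.

To compare with $F$, process its vertices from the leaves. Mark a vertex if at least $y$ units of demand reach it without having met an earlier mark. There are at most $w/y$ marks. The paths to the roots from the marks and from $\Pi$ split, at these vertices and where they merge, into at most $2(|\Pi|+w/y)$ edge-disjoint paths. Each consists of a low part followed by at most one part for each high type. Replace the low part by a link of type $t-1$, and each high part by a link of its own type. No toll increases, so the result is a trunk. Its fixed charges are at most those of the high edges of $F$, plus $f^-\Delta$ for each path.

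Now send each terminal along $F$ to the first mark or root. This puts less than $y$ units on every edge. Low edges keep their types. On high edges we use type $t-1$, which by \eqref{eq:y} costs at most $2\eta$ times the fixed charge of the edge. Together with the trunk, this gives value at most
\[
\val(F)+2\eta\tau(F)+2(|\Pi|+w/y)f^-\Delta .
\]
The recursive call for this trunk loses at most $\theta(2\tau(F)+\Delta\phi^-(w))$. Since $f^-w/y\le\theta\phi^-(w)$, the bound follows.

\emph{Case 2: $w>Ky$.} We split the demand by shortest path separators \cite{LT79}. Take a shortest path tree of $H$, and triangulate $H$ with dummy edges, adding dummy leaves first if it has fewer than three vertices. The non-tree edges define a tree of maximum degree 3 on the triangles, which we root arbitrarily. Assign each terminal to an incident triangle.

Working from the leaves, select at most $w/(Ky)$ triangles so that every component left by their removal has demand at most $Ky$. Close the selection under least common ancestors, which at most doubles it. The remaining triangles form $O(w/(Ky))$ components, which we call \emph{groups}. Each group is adjacent to at most two selected triangles. It is therefore separated from the other triangles by at most two fundamental cycles. Their vertices lie on at most four root paths, which start at corners of selected triangles.

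Let $\bar\p$\llap{}$\!\!$ be replaced by the following notation: for a vertex $v$, put
\[
\bar\pi(v)=\min_z\{\pi(z)+s_md_H(v,z)\},
\]
where $z$ ranges over the portals. No network lets a unit leave from $v$ for less. On the root path from each corner of a selected triangle, choose $O(1/\theta)$ \emph{stations}, so that every vertex of the path is within $\theta\Delta$ of one along the path. With type $m$, buy these paths in both directions, a link from each station to the portal that attains $\bar\pi$, and links between all pairs of portals. The last links satisfy \eqref{eq:support} if any network does; if they do not, we report failure. The fixed charges total
\begin{equation}
\label{eq:sep}
O\Bigl(\bigl(\Lambda^4+\tfrac1\theta\bigr)\frac{w}{Ky}\,f_m\Delta\Bigr)=O(\theta)s^-w\Delta .
\end{equation}
Terminals assigned to selected triangles lie on bought paths and use them. For each group, we apply Case 1 in $H$ to the group's terminals, with $\Pi=\emptyset$. Its portals are the original portals and the stations on its four paths, priced by $\bar\pi$.

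We obtain a monotone forest for each group as follows. Its terminals follow $F$ until they reach a root or one of the four paths. In the latter case they continue to a nearest station, with type $m$, along a breadth-first forest of these paths. This adds at most $2s_m\theta\Delta$ to the total paid by each unit. The same bound holds for the terminals of selected triangles.

Different groups use disjoint sets of edges of $F$, and the new fixed charges in their forests are within \eqref{eq:sep}. Hence, summed over the groups, $\val$ and $\tau$ each increase by $O(\theta)s^-w\Delta$. The values of $\phi^-$ at the group demands sum to at most $O(w/y)f^-+s^-w=O(s^-w)$. Adding the bounds from Case 1 completes the proof.
\end{proof}

\subsection{Dividing the Graph into Cells}
\label{sect:divide}
In an optimal forest, loads do not decrease toward the exits. Its high edges are therefore connected to the exits, and each unit pays at least $s^-$ per edge before it meets a high edge or an exit. Joining the exits takes at most $\kappa D$ edges. By \eqref{eq:Z} and Theorem \ref{th:rob}, we can compute a tree $T$ that has at least one edge, contains all exits, and satisfies
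\begin{equation}
\label{eq:T}
f_t|T|+s^-\sum_vw_vd(v,T)=O(Z).
\end{equation}

Let $M$ be a connected subgraph of $G$ containing $T$. Cutting $G$ open along $M$ gives a plane graph $B$ for each face of $M$, which we call a \emph{brick}. Its boundary $\partial B$ is a cycle. Every edge of $M$ has two \emph{sides}, and each side is an edge of one such cycle. Let $d_B$ and $d_\partial$ denote distance in $B$ and in $\partial B$. An arc of $\partial B$ is \emph{$c$-straight} if each of its subarcs is at most $c$ times as long as the distance in $B$ between its ends. Cutting a brick further preserves this property.

\begin{lemma}
\label{lm:bricks}
We can compute in polynomial time a connected subgraph $M\supseteq T$ with $|M|=O(|T|/\eta)$, such that in every brick $B$:
\begin{enumerate}
\item[(a)] $\partial B$ is a union of at most five $(1+\eta)$-straight arcs;
\item[(b)] $d_\partial(v,v')\le50d_B(v,v')$ for all $v,v'\in\partial B$.
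\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Strips.} Start with $M=T$, which has one brick of perimeter $2|T|$. Call a boundary arc \emph{slack} if its length exceeds $1+\eta$ times the distance between its ends. A brick with no slack arc of at most half its perimeter satisfies (a) and (b), and we leave it alone.

Otherwise, take a shortest slack arc $A$ and a shortest path $P$ in the brick between its ends. No proper subarc of $A$ is slack, so $P$ avoids the interior of $A$. Add $P$ to $M$, and set aside the \emph{strip} bounded by $A\cup P$. The total perimeter of the bricks not set aside decreases by at least $|A|-|P|\ge\eta(|A|+|P|)/3$. When this process ends, the total perimeter of all bricks is therefore $O(|T|/\eta)$.

The arc $A$ is a union of two $(1+\eta)$-straight arcs. It is also 4-straight, because removing its last edge shows that $|A|\le(1+\eta)(|P|+1)+1\le4|P|$.

\emph{Rungs.} We cut each strip along paths from $A$ to $P$, called \emph{rungs}. The two common ends of $A$ and $P$ count as rungs of length zero. Each current brick $B$ is bounded by arcs $A'\subseteq A$ and $P'\subseteq P$, and by two rungs. We maintain that each rung is a shortest path, and that each vertex $r$ on it is within $2d_B(r,A')$ of its end on $A'$ and within $2d_B(r,P')$ of its end on $P'$. Consequently, for $v\in A'\cup P'$, the boundary arc from $r$ along the rung and then along the side containing $v$ has length at most
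\begin{equation}
\label{eq:14}
2d_B(r,v)+4\cdot3d_B(r,v)=14d_B(r,v).
\end{equation}

Choose $a\in A'$ and $b\in P'$ to maximize $d_\partial(a,b)-20d_B(a,b)$. If the maximum is positive, add a shortest path from $a$ to $b$ as a new rung. By \eqref{eq:14}, it avoids both old rungs. Let $r$ be on the new rung and let $v\in A'$. Comparing $(a,b)$ with $(v,b)$ gives
\[
20\bigl(d_B(a,r)-d_B(v,r)\bigr)\le d_\partial(a,v)\le4\bigl(d_B(a,r)+d_B(v,r)\bigr).
\]
Hence $d_B(a,r)\le2d_B(v,r)$, and the same argument applies to $P'$. This maintains the invariant, and shows that the new rung meets the boundary only at its ends. We repeat as long as possible.

Every final brick satisfies (a). Property (b) follows from straightness, \eqref{eq:14}, and the stopping rule, except for pairs $r\in Q$, $r'\in Q'$ on two different rungs of positive length. Suppose that $Q'$ was added later than $Q$, and let $\beta=|A'|+|Q|+|P'|$. The rule for adding $Q'$ gives $\beta>20|Q'|$. Applying \eqref{eq:14} to $r$ and both ends of $Q'$ gives $\beta\le14(2d_B(r,r')+|Q'|)$. Thus the perimeter $\beta+|Q'|$ is at most $98d_B(r,r')$, which proves (b).

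Finally, $\beta>20|Q'|$ also holds when $|Q|=0$, and $|Q|\le|A'|+|P'|+|Q'|$ since $Q$ is a shortest path. These inequalities give $|Q|+|Q'|\le2(|A'|+|P'|)$. The rungs therefore at most triple the total perimeter.
\end{proof}

We call the ends of the arcs in (a) \emph{corners}. Next we divide each brick $B$ by distance from its boundary. Number the boundary vertices consecutively from 0, and let $h(v)=d_B(v,\partial B)$. Choose $U\in[0,1)$ and $R\in[1,2]$ uniformly and independently. The \emph{scales} are the numbers $\rho=\Lambda^{j+U}$ in $(1/\Lambda,n]$, with $j$ an integer.

For a scale $\rho$, let $L=\Lambda^2\rho$. The \emph{centers} of this scale are the boundary vertices whose numbers are multiples of $\lfloor L\rfloor$. A \emph{cell} $c$ is specified by a brick, a scale $\rho_c=\rho$, and a center. It has the following parts.
\begin{itemize}
\item Its \emph{members} are the vertices $v$ with $\rho\le h(v)<\Lambda\rho$ for which this center is the first one within distance $RL$ in $B$. Some center is always within distance $L$ of $v$, so each vertex outside $M$ is a member of exactly one cell. Let $w_c$ be the total demand of the members.
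\item Its \emph{shadow} is the subgraph of $\partial B$ induced by the vertices within boundary distance $200L$ of the center. This is an arc or the whole cycle.
\item Its \emph{portals} are the vertices of the shadow whose numbers are multiples of $\lceil\rho\rceil$. There are at most $500\Lambda^2$ of them.
\item Its graph $H_c$ is the subgraph of $B$ induced by the vertices within distance $200L$ of the center.
\end{itemize}
Both the diameter of $H_c$ and the length of the shadow are at most $\Delta_c=500L$. By Lemma \ref{lm:bricks}(b), any boundary vertex nearest to a member $v$ is within boundary distance $150L$ of the center. Hence $v$ is within distance $h(v)+\rho\le2h(v)$ of a portal in $H_c$. Each side of an edge lies in $O(1)$ shadows per scale, and so in $O(\log n)$ shadows altogether.

A cell is \emph{major} if it has at least two portals and, in addition, $w_c\ge y$ or its shadow contains a corner. The other cells are \emph{minor}.

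\begin{lemma}
\label{lm:size}
We have $\sum_cs^-w_c\rho_c=O(Z)$ and $\sum_{c\text{ \rm major}}\Delta_c=O(\Lambda^2/\eta)\,Z/f_t$.
\end{lemma}
\begin{proof}
A member $v$ of $c$ has $\rho_c\le h(v)\le d(v,T)$, so the first bound follows from \eqref{eq:T}. Since $s^-y=\eta f_t$, it implies the second bound for the cells with $w_c\ge y$.

A cell with two portals has $\rho_c<|\partial B|$. In each brick, only $O(1)$ shadows per scale contain a corner. The remaining major cells of a brick thus contribute a geometric sum of order $\Lambda^2|\partial B|$. Now use $|M|=O(Z/(\eta f_t))$.
\end{proof}

Let $G'$ consist of $M$ and a separate copy of each $H_c$. Each portal in a copy is joined to its vertex of $M$ by a \emph{connector} of length zero. The exits and the terminals on $M$ stay on $M$. Every other terminal is placed in the copy for its cell. A network in $G'$ maps to a network in $G$ of no greater value.

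\begin{lemma}
\label{lm:struct}
Charge the edges of $M$ according to $\phi^0$, and the edges of the copies according to $\phi$. For some $U$ and $R$, there is a flow in $G'$ of cost at most $\OPT+O(\eta)Z$ that never enters a minor cell from $M$.
\end{lemma}
\begin{proof}
Take an optimal forest in $G$. Its transport cost is $O(Z)$. We transfer its arcs to $G'$, keeping those that lie in $M$. Let $(v,v')$ be an arc inside a brick $B$.

If both ends are members of one cell, we use the copy of the arc in that cell. If exactly one end is on $\partial B$, the other is a member of a cell with $\rho\le1$. The boundary end is then a portal of that cell, and we again use the copy. If both ends are on $\partial B$, we use a cell with $\rho\le1$ and center nearest to $v$ along the boundary. By Lemma \ref{lm:bricks}(b), both ends are portals of this cell.

In the remaining case, $v$ and $v'$ are members of different cells. Let $h=\min\{h(v),h(v')\}$. We route the arc's flow from $v$ to a nearest portal of its cell, along $\partial B$ in $M$ to the portal of the other cell nearest to $v'$, and then to $v'$. By Lemma \ref{lm:bricks}(b), this path has length $O(h)$.

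The two vertices have different scales with probability at most $1/(h\ln\Lambda)$. If they have the same scale, only centers within distance $2L+1$ of $v$ can separate them. There are $O(1)$ such centers, by Lemma \ref{lm:bricks}(b) again. Each separates them with probability at most $1/L\le1/(\Lambda h)$. The expected additional length is therefore $O(\eta)$ per arc. By subadditivity, for some $U$ and $R$ the cost increases by $O(\eta)Z$.

In each minor cell, split the flow into two parts. The \emph{own flow} carries the cell's terminals to their first connector. The \emph{through flow} is the rest, and runs between portals. If there is one portal, we delete the through flow. Otherwise $w_c<y$. By Lemma \ref{lm:split}, we lose a factor of at most $1+2\eta$ by charging the two parts separately, the own flow by $\phi$ and the through flow by $\phi^0$.

The shadow of such a cell has no corner, so it is a $(1+\eta)$-straight path. Identify it with an interval of the real line. The map
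\[
v\mapsto\min\{z+(1+\eta)d_B(v,z):z\text{ a vertex of the shadow}\},
\]
truncated to this interval, fixes the vertices of the shadow and is $(1+\eta)$-Lipschitz. It takes the through flow to a flow along the shadow with the same supplies at the portals. By subadditivity, the cost under $\phi^0$ grows by a factor of at most $1+\eta$. We place this flow on $M$.
\end{proof}

The cells are determined by comparing $O(\log n)$ fixed multiples of $\Lambda^U$ and $R\Lambda^U$ with polynomially bounded integers. There are thus polynomially many outcomes, and the algorithm tries rational values of $\Lambda^U$ and $R$ for each. From now on, we fix an outcome for which Lemma \ref{lm:struct} holds.

\subsection{Analysis of Multiple Cells}
\label{sect:multi}
Define the potential
\[
u(v)=\min\{\pi(z)+s_md(v,z):z\text{ an exit}\}
\]
on $G$, and use it for all copies of $v$ in $G'$. The \emph{reduced toll} of a link from $v$ to $v'$ is its toll plus $u(v')-u(v)$. The \emph{reduced price} of an exit $z$ is $\pi(z)-u(z)$. These quantities are nonnegative, and the cheapest exit has reduced price zero. Using them lowers the cost of every flow by the same amount, $C_0=\sum_vw_vu(v)\ge0$.

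Call an edge of $M$ \emph{free} if it is selected by Theorem \ref{th:klein}, or if one of its sides lies in the shadows of more than $K$ major cells. Let $S$ be a maximal forest of free edges. Then $M/S$ has treewidth $O(K)$, and its faces correspond to those of $M$. By Lemmas \ref{lm:bricks} and \ref{lm:size},
\begin{equation}
\label{eq:S}
f_m|S|\le\frac{f_m}{K}\Bigl(|M|+\sum_{c\text{ major}}\Delta_c\Bigr)=O(\eta^2)Z .
\end{equation}
The edges of $M/S$ keep the reduced tolls that they had in $M$.

A cell is \emph{open} if it is major and its shadow contains an edge that is not free. All other cells are \emph{closed}. Each side lies in at most $2K$ shadows of open cells. Indeed, any such shadow contains the nearest non-free side in one of the two directions around the face.

We now describe solutions by their dual variables. Let $\zeta=\phi(W)/W$. Since $\phi(W)\le f^-+s^-W$ and $f^-\le\gamma\phi(W)$, we have $\zeta\le2s^-$. Let $\mathcal E$ consist of the numbers $\zeta((1+\eta/n^2)^i-1)$ in $[0,3s^-n]$, with $i$ an integer. This set has polynomial size.

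A \emph{labeling} gives each vertex $v$ of $M/S$ a label $\lambda(v)\in\mathcal E$ and a \emph{pointer}. The pointer is one of the following:
\begin{enumerate}
\item An exit at $v$. Then $\lambda(v)$ must exceed its reduced price.
\item An edge from $v$ to some $v'$, together with a type. Then $\lambda(v)$ must exceed $\lambda(v')$ plus the reduced toll.
\item An open cell, together with one of its portals at $v$.
\end{enumerate}
A labeling defines a local problem in each $H_c$. For an open cell, portal $z$ has price $u(z)+\lambda(z)$, and $\Pi$ is the set of portals named with this cell in pointers. For a closed cell, $\Pi=\emptyset$, and the prices are the same except that each label is first rounded up to a multiple of $\theta s^-\Delta_c$.

The labeling is \emph{feasible} if the algorithm of Lemma \ref{lm:local} succeeds in every cell. Its \emph{cost} is the sum of three kinds of terms:
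\begin{itemize}
\item the fixed charge of each edge named in a pointer;
\item $w_v\lambda(v)$ for each terminal $v$ on $M$;
\item for each cell, the value returned by Lemma \ref{lm:local}, minus $\sum w_vu(v)$ over its members.
\end{itemize}
The labeling is \emph{smooth} if, for every cell $c$, the labels on its shadow differ by at most $3s^-\Delta_c$.

\begin{lemma}
\label{lm:exist}
Some smooth feasible labeling has cost at most $\OPT-C_0+O(\eta)Z$.
\end{lemma}
\begin{proof}
Take the flow of Lemma \ref{lm:struct}, pass to reduced costs, and contract $S$. The reduced arc costs are concave and nondecreasing, so the contraction does not increase the cost. All portals of a closed major cell now attach to one vertex, and we delete its through flow. Apply Lemma \ref{lm:forest}, allowing the connectors of closed cells only in the direction of $M$. We obtain a forest $F$ of reduced cost at most $\OPT-C_0+O(\eta)Z$, which is $O(Z)$.

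Give each edge of $F$ its smallest optimal type. On $M$ we use only the types from $t-1$ to $m$, with the charge $f^-$ waived. Let $F_c$ be the part of $F$ in $H_c$. Its roots are portals, and its types do not decrease toward them. The toll of a path exceeds its reduced toll by at most $s_mD$, so $\sum_c\tau(F_c)=O(Z)$.

Add to $F$ all edges of $M/S$, in both directions and with type $t-1$. For a vertex $v$ of $M/S$, let $\mu(v)$ be the least total of reduced tolls and reduced price from $v$ in this network. Then $\mu$ changes by at most $2s^-$ along an edge, and $\mu\le2s^-n$. Choose the pointers from a shortest path tree.

Proceeding away from the exits, let $\lambda(v)$ be the least element of $\mathcal E$ that exceeds the reduced toll to the next vertex of $M/S$ plus the label of that vertex. If the pointer is an exit, use its reduced price instead. By induction along the tree,
\[
\mu(v)+\zeta\le\lambda(v)+\zeta\le(1+\eta/n^2)^n(\mu(v)+\zeta).
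\]
Hence $0\le\lambda(v)-\mu(v)\le(2\eta/n)(\mu(v)+\zeta)\le s^-$. The labels therefore exist and the labeling is smooth. Each $F_c$ is a monotone forest for its local problem, since \eqref{eq:support} is the strict inequality just imposed on the labels. Thus the labeling is feasible.

Suppose that we used $F_c$ in each cell, $\mu$ in place of the labels, no rounding, and no charge $f^-$ on $M$. The cost would then be at most the reduced cost of $F$. Restoring the charges adds at most $f^-(|M|+1)=O(\eta)Z$. Replacing $\mu$ by $\lambda$ adds at most $2\eta(O(Z)+\zeta W)=O(\eta)Z$. The rounding in closed cells and the errors in Lemma \ref{lm:local} add at most
\[
O(\eta)\sum_c\tau(F_c)+O(\theta)\sum_c\Delta_c\phi^-(w_c)+O(\Lambda^2)f^-\sum_{c\text{ major}}\Delta_c .
\]
The first term is $O(\eta)Z$. By Lemma \ref{lm:size}, the third is $O(\gamma\Lambda^4/\eta)Z=O(\eta)Z$.

For the second term, it suffices to show that $\sum_c\rho_c\phi^-(w_c)=O(Z)$. If $w_c\ge y$, then $\phi^-(w_c)\le2s^-w_c$, and Lemma \ref{lm:size} applies. If $0<w_c<y$, then $\phi^-(w_c)<f_t$, so $\phi^-(w_c)=\phi(w_c)$. An edge of $F_c$ that carries $\xi$ units of the cell's own demand contributes at least $\phi(\xi)\ge\xi\phi(w_c)/w_c$ to $\tau(F_c)$. Every unit travels at least $\rho_c$, so $\rho_c\phi(w_c)\le\tau(F_c)$.
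\end{proof}

\begin{lemma}
\label{lm:dp}
In polynomial time, we can find a feasible labeling that costs no more than any smooth feasible labeling.
\end{lemma}
\begin{proof}
If $M/S$ has fewer than two edges, we enumerate the labelings. Otherwise, introduce a variable for each side of an edge of $M/S$. Its value records:
\begin{enumerate}
\item the labels and pointers of the two ends of the edge;
\item for each open cell whose shadow contains the side, its portal labels and its set $\Pi$;
\item for each closed cell whose shadow contains the side, its rounded portal labels.
\end{enumerate}
The first two items have a constant number of entries, each with polynomially many choices. In the third, we allow only entries within $4s^-\Delta_c$ of the label of a fixed end of the edge. This excludes no smooth labeling. There are $O(\Lambda^2\log n)$ such entries, each with $O(1/\theta)$ choices. Every variable therefore has polynomially many values.

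Within a variable, entries about a portal at an end of the edge must agree with item 1. Two variables must agree on everything that both record if they are the two sides of one edge, or are consecutive around a face.

These constraints connect all sides at a vertex, and all uncontracted sides of a shadow. If a shadow has an uncontracted side, each of its portals is at an end of such a side. Otherwise its cell is closed, and the local problem depends on a single label. Consistent assignments therefore describe labelings correctly. Every cost term and feasibility condition can be evaluated at one variable, to which we assign it.

The constraint graph is the medial graph of $M/S$ with each vertex split in two. By Theorem \ref{th:medial}, its treewidth is $O(K)$. Dynamic programming over a tree decomposition finds a cheapest consistent assignment in polynomial time.
\end{proof}

\begin{lemma}
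\label{lm:convert}
A feasible labeling of cost $C$ yields in polynomial time a flow in $G$ of cost at most $C+C_0+O(\eta)Z$.
\end{lemma}
\begin{proof}
Form a network in $G'$ from the edges named in pointers, the networks returned for the cells, and the edges of $S$ in both directions. For now, give the edges of $S$ zero fixed charge and zero reduced toll. A pointer that is not an exit leads to a vertex with a strictly smaller label, at a reduced toll below the difference of the labels. Hence a unit at $v$ can leave for a reduced total of at most $\lambda(v)$. The reduced value of the network is thus at most $C$.

Take a shortest path forest of this network, and process it from the leaves. Mark $v$ if some directed path ends with the arc leaving $v$, contains more than $\eta D$ edges of $S$, and uses no arc leaving an earlier mark. These paths are edge-disjoint, so there are at most $|S|/(\eta D)$ marks. Each terminal meets at most $\eta D$ edges of $S$ before its first mark or exit.

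Buy the used edges of $S$ with type $m$. From each mark $v$, buy a link of type $m$ to the exit that attains $u(v)$. This link has reduced toll zero, and that exit has reduced price zero. Let each terminal take this link at its first mark. Reduced tolls are nonnegative, so omitting the rest of its path does not increase its cost. An edge of $S$ has true reduced toll at most $2s_m$. The total increase is at most
\[
f_m|S|+f_mD\,\frac{|S|}{\eta D}+2\eta s_mDW=O(\eta)Z
\]
by \eqref{eq:Z} and \eqref{eq:S}. We map the network to $G$ and add back $C_0$.
\end{proof}

The resulting algorithm is as follows.
\begin{quote}
\small
\textbf{Algorithm} \textsc{FixedTangents}
\begin{enumerate}
\item If only one type is needed, route along shortest paths and stop.
\item Compute $t$, the tree $T$, and the subgraph $M$.
\item For each outcome of $U$ and $R$:
\begin{enumerate}
\item Form the cells and the forest $S$.
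\item Search for a labeling by Lemma \ref{lm:dp}. Evaluate the cells by Lemma \ref{lm:local}, which calls \textsc{FixedTangents} with the low types.
\item If a labeling is found, convert it to a flow by Lemma \ref{lm:convert}.
\end{enumerate}
\item Return the cheapest flow.
\end{enumerate}
\end{quote}

\begin{theorem}
\label{th:few}
Statement $\mathcal P(m)$ holds for every $m$.
\end{theorem}
\begin{proof}
By Lemmas \ref{lm:exist}--\ref{lm:convert}, the algorithm returns a flow of cost at most $\OPT+O(\eta)Z$. We choose $\eta$ small enough in terms of $\epsilon$ and $\kappa$. There are polynomially many recursive calls, each of polynomial size. They have fewer types, and their accuracy and number of exits depend only on $m$, $\kappa$, and $\epsilon$.
\end{proof}

\section{General Concave Costs}
\label{sect:general}
We return to problem \eqref{mp}. Let $\epsilon\le1/2$. Constants hidden in $O(\cdot)$ are now absolute. We first remove the assumption of unit lengths, and turn the additive error into a relative one.

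\begin{lemma}
\label{lm:radial}
For fixed $m$ and $\epsilon$, problem \eqref{mp} has a deterministic polynomial-time $(1+O(\epsilon))$-approximation algorithm on planar graphs when $\phi$ has at most $m$ types and $f_1=0$.
\end{lemma}
\begin{proof}
We may assume that every edge has positive length and is a shortest path between its ends, and that $w_o=0$. Let $\Gamma=3^{\lceil1/\epsilon\rceil}$, and choose $U\in[0,1)$ uniformly. For each threshold $\rho=\Gamma^{j+U}$, the terminals whose distance from $o$ lies in $[\rho,\Gamma\rho)$ form a \emph{band}. We solve each nonempty band separately, in the subgraph induced by the vertices within distance $\Gamma\rho$ of $o$.

To bound the loss, view the edges of an optimal tree as intervals. Let the flow of a band follow the tree until its distance from $o$ is $\rho$ or $\Gamma\rho$, and then take a shortest path to $o$. The initial parts cost at most $\OPT$ over all bands.

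A point of an edge $e$ at a threshold distance $\rho$ adds at most $2\rho\phi(x_e)$. Thresholds have density $1/(\rho\ln\Gamma)$, so the expected addition is at most $2\OPT/\ln\Gamma$. By Lemma \ref{lm:forest} in the subdivided graph, each band then has an equally cheap solution that uses only whole edges. Thus for some $U$, the band optima sum to at most $(1+2\epsilon)\OPT$. There are polynomially many outcomes of $U$, and we try them all.

A band with total demand $W'$ has optimum at least $\rho\phi(W')$, since $\phi(\xi)\ge\xi\phi(W')/W'$ for $\xi\le W'$. Round its edge lengths up to multiples of $\epsilon\rho/n$. This adds at most $\epsilon\rho\phi(W')$ to the cost of any tree. Subdividing and rescaling gives a priced instance of polynomial size, with one exit of price zero, in which $Z$ is $O(\Gamma)$ times the optimum. Apply Theorem \ref{th:few} with accuracy $\epsilon/\Gamma$.
\end{proof}

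\subsection{Applying the Technique}
We now divide the tangents of $\phi$ into blocks of constant size. Assume that $\phi(W)>0$, since otherwise any tree is optimal. Let $Y_0$ be the smallest positive demand. The positive loads in any tree lie in $[Y_0,W]$.

Consider the grid that consists of $W$ and the numbers $Y_0(1+\epsilon)^k<W$. Given $Y_i<W$, let $Y_{i+1}$ be the first later grid point $\xi$ with
\begin{equation}
\label{eq:growth}
\phi(\xi)\ge(1+\epsilon)\phi(Y_i)\qquad\text{and}\qquad\frac{\phi(\xi)}{\xi}\le\frac{\phi(Y_i)}{(1+\epsilon)Y_i}.
\end{equation}
If there is none, let $Y_{i+1}=W$. On each interval $[Y_i,Y_{i+1}]$, one of $\phi(\xi)$ and $\phi(\xi)/\xi$ varies by a factor of at most $(1+\epsilon)^2$.

Interpolate $\phi$ linearly at $0,Y_0,Y_1,\dots,W$, and extend it as a constant beyond $W$. The new function is concave and nondecreasing. By the preceding observation, it is within a factor of $(1+\epsilon)^2$ of $\phi$ on $[Y_0,W]$. As we will return a tree, we may replace $\phi$ by this function.

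For $X>0$, let $g_X(\xi)=\phi(X)\min\{\xi/X,1\}$, and note that $g_X\le\phi$. Fix $q=\lceil\epsilon^{-2}\rceil$ and a residue modulo $q$. Let $X_1<\dots<X_r$ be the points $Y_i$ whose indices have this residue. For $j=0,\dots,r$, define
\[
\psi_j(\xi)=\min\Bigl\{\frac{\phi(X_j)}{X_j}\,\xi,\ \phi(\xi),\ \phi(X_{j+1})\Bigr\}+g_{X_{j+1}}(\xi),
\]
omitting the terms that involve $X_0$ or $X_{r+1}$. Each $\psi_j$ is concave and has at most $q+2$ types, the first with zero fixed charge. Let $\OPT(\psi)$ be the optimum of \eqref{mp} with cost function $\psi$.

\begin{lemma}
\label{lm:blocks}
For some residue, $\sum_j\OPT(\psi_j)\le(1+O(\epsilon))\OPT(\phi)$.
\end{lemma}
\begin{proof}
Fix $\xi$. For the index $j$ with $X_j\le\xi<X_{j+1}$, the minimum in $\psi_j$ equals $\phi(\xi)$. For a smaller index $i$, it is at most $g_{X_{i+1}}(\xi)$. For a larger index $i$, it is at most $g_{X_i}(\xi)$. Hence
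\[
\sum_j\psi_j\le\phi+2\sum_jg_{X_j}.
\]
By \eqref{eq:growth}, the numbers $g_{Y_i}(\xi)$ decrease geometrically as $Y_i$ moves away from $\xi$ in either direction, with the possible exception of the point $W$. Therefore $\sum_ig_{Y_i}\le O(1/\epsilon)\phi$. Evaluate these inequalities on a tree that is optimal for $\phi$, and average over the $q$ residues.
\end{proof}

\begin{lemma}
\label{lm:combine}
For $j=0,\dots,r$, let $T_j$ be a tree solution whose cost under $\psi_j$ is $C_j$. In polynomial time, we can find a tree solution whose cost under $\phi$ is at most $\sum_jC_j$.
\end{lemma}
\begin{proof}
We gather the demand in stages, starting with $w^0=w$. In stage $j<r$, let $X=X_{j+1}$. Place consecutive half-open intervals of lengths $w^j_v$ on a line, taking the terminals in depth-first order of $T_j$. Overlay a grid with spacing $X$ and a uniformly random offset. Let $w^{j+1}_v$ be $X$ times the number of grid points in the interval of $v$. Then $w^{j+1}$ has conditional expectation $w^j$, and the demand of every subtree is rounded to an adjacent multiple of $X$.

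Send flow on $T_j$ to change $w^j$ into $w^{j+1}$, with the sink supplying or absorbing the difference. Consider an edge whose subtree has demand $\xi$ under $w^j$. Its flow is at most $X$ in absolute value. If $\xi<X$, the flow equals $\xi$ with probability $1-\xi/X$. The expected cost per unit length is thus at most $\min\{\phi(\xi),\phi(X)\}+g_X(\xi)$. This equals $\psi_j(\xi)$, because $\xi$ is a multiple of $X_j$ when $j\ge1$. In stage $r$, we send $w^r$ to the sink on $T_r$, at its cost under $\psi_r$.

Before stage $j$, let $\Phi$ be the cost already incurred plus the sum over $i\ge j$ of the cost under $\psi_i$ of routing $w^j$ on $T_i$. Initially $\Phi=\sum_jC_j$. By the preceding bound and Jensen's inequality, a stage does not increase $\Phi$ in expectation. Each stage has at most $n+1$ outcomes, so we can choose one that does not increase $\Phi$.

The flows of all stages add up to a feasible flow. By subadditivity, its cost is at most $\sum_jC_j$. Lemma \ref{lm:forest} turns it into a tree.
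\end{proof}

\begin{theorem}
\label{th:main}
For every fixed $\epsilon>0$, there is a deterministic polynomial-time $(1+\epsilon)$-approximation algorithm for problem \eqref{mp} on planar graphs, with arbitrary demands and an arbitrary nondecreasing concave cost function.
\end{theorem}
\begin{proof}
For each of the $q$ residues, compute trees $T_j$ for the functions $\psi_j$ by Lemmas \ref{lm:radial} and \ref{lm:forest}, and combine them by Lemma \ref{lm:combine}. The number of functions is polynomial in the size of the input. By Lemma \ref{lm:blocks}, the best result is a $(1+O(\epsilon))$-approximation. Rescaling $\epsilon$ gives the theorem.
\end{proof}

\section{Cost-Distance Trees and Capacitated Cables}
\label{sect:appl}
In the uniform cost-distance problem, we are given terminals with weights $w_v\ge0$. We seek a tree $T$ that contains the terminals and $o$, and minimizes $\ell(T)+\sum_vw_vd_T(v,o)$.

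\begin{theorem}
The uniform cost-distance Steiner tree problem has a polynomial-time approximation scheme on planar graphs.
\end{theorem}
\begin{proof}
Raise the weight of each terminal with weight zero to $\epsilon/n$. This adds at most $\epsilon\ell(T)$ to the objective of any tree $T$. The problem is now \eqref{mp} with $\phi(\xi)=1+\xi$ for $\xi>0$, and Theorem \ref{th:main} applies.
\end{proof}

In the capacitated cable model, type $i$ has capacity $b_i$ and cost $c_i$ per unit length. Any number of copies may be installed on an edge, and their total capacity must cover its flow.

\begin{theorem}
Single-sink buy-at-bulk with capacitated cables has a polynomial-time $(2+\epsilon)$-approximation algorithm on planar graphs, whether or not a demand may be split among several paths.
\end{theorem}
\begin{proof}
Let $\phi(\xi)=\min_ic_i(1+\xi/b_i)$ for $\xi>0$. A load $\xi$ can be covered by copies of one type at cost at most $\phi(\xi)$. Conversely, in any set of cables covering $\xi$, let $i$ minimize $c_i/b_i$. The set costs at least $\max\{c_i,\xi c_i/b_i\}\ge\phi(\xi)/2$. Apply Theorem \ref{th:main} with accuracy $\epsilon/2$. The solution is a tree, so every demand follows a single path.
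\end{proof}

\begin{thebibliography}{CLPP23}
\small
\bibitem[ARR98]{ARR98} S. Arora, P. Raghavan, and S. Rao. Approximation schemes for Euclidean $k$-medians and related problems. In \emph{STOC}, 1998.
\bibitem[BHM11]{BHM11} M. Bateni, M. Hajiaghayi, and D. Marx. Approximation schemes for Steiner forest on planar graphs and graphs of bounded treewidth. \emph{J. ACM}, 58(5), 2011.
\bibitem[BKM09]{BKM09} G. Borradaile, P. Klein, and C. Mathieu. An $O(n\log n)$ approximation scheme for Steiner tree in planar graphs. \emph{ACM Trans. Algorithms}, 5(3), 2009.
\bibitem[CCG+11]{CCG11} A. Czumaj, J. Czyzowicz, L. G\c{a}sieniec, J. Jansson, A. Lingas, and P. Zylinski. Approximation algorithms for buy-at-bulk geometric network design. \emph{Int. J. Found. Comput. Sci.}, 22(8):1949--1969, 2011.
\bibitem[CJ26]{CJ26} C. Chekuri and R. Jain. Length-constrained network design in planar digraphs. arXiv:2607.25811, 2026.
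\bibitem[CKR04]{CKR04} G. Calinescu, H. Karloff, and Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34(2), 2004.
\bibitem[CLPP23]{CLPP23} V. Cohen-Addad, H. Le, M. Pilipczuk, and M. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. In \emph{FOCS}, 2023.
\bibitem[FHS23]{FHS23} J. Foos, S. Held, and Y. Spitzley. Tighter approximation for the uniform cost-distance Steiner tree problem. In \emph{APPROX}, 2023.
\bibitem[GI06]{GI06} F. Grandoni and G. Italiano. Improved approximation for single-sink buy-at-bulk. In \emph{ISAAC}, 2006.
\bibitem[GJ77]{GJ77} M. Garey and D. Johnson. The rectilinear Steiner tree problem is NP-complete. \emph{SIAM J. Appl. Math.}, 32(4), 1977.
\bibitem[GKR03]{GKR03} A. Gupta, A. Kumar, and T. Roughgarden. Simpler and better approximation algorithms for network design. In \emph{STOC}, 2003.
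\bibitem[GMM01]{GMM01} S. Guha, A. Meyerson, and K. Munagala. A constant factor approximation for the single sink edge installation problem. In \emph{STOC}, 2001.
\bibitem[GP12]{GP12} A. Goel and I. Post. One tree suffices: A simultaneous $O(1)$-approximation for single-sink buy-at-bulk. \emph{Theory Comput.}, 8, 2012.
\bibitem[GR10]{GR10} F. Grandoni and T. Rothvo{\ss}. Network design via core detouring for problems without a core. In \emph{ICALP}, 2010.
\bibitem[Kle06]{Kle06} P. Klein. A subset spanner for planar graphs, with application to subset TSP. In \emph{STOC}, 2006.
\bibitem[Kle08]{Kle08} P. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. \emph{SIAM J. Comput.}, 37(6), 2008.
\bibitem[KRY95]{KRY95} S. Khuller, B. Raghavachari, and N. Young. Balancing minimum spanning trees and shortest-path trees. \emph{Algorithmica}, 14(4), 1995.
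\bibitem[LN05]{LN05} J. Lee and A. Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160(1), 2005.
\bibitem[LT79]{LT79} R. Lipton and R. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36(2), 1979.
\bibitem[MMP08]{MMP08} A. Meyerson, K. Munagala, and S. Plotkin. Cost-distance: Two metric network design. \emph{SIAM J. Comput.}, 38(4), 2008.
\bibitem[MS12]{MS12} T. Magnanti and D. Stratila. Strongly polynomial primal-dual algorithms for concave cost combinatorial optimization problems. arXiv preprint, February 2012.
\bibitem[NV26]{NV26} S. Nematollahi and D. Vaz. Buy-at-bulk facility location on trees. arXiv:2608.26337, 2026. Conference version in \emph{WAOA}, 2025.
\bibitem[Per26]{Per26} E. Perner. Pairwise reconnection for uniform cost-distance Steiner trees. arXiv:2611.09374, 2026.
\bibitem[SCRS97]{SCRS97} F. Salman, J. Cheriyan, R. Ravi, and S. Subramanian. Buy-at-bulk network design: Approximating the single-sink edge installation problem. In \emph{SODA}, 1997.
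\bibitem[SK04]{SK04} C. Swamy and A. Kumar. Primal-dual algorithms for connected facility location problems. \emph{Algorithmica}, 40(4), 2004.
\bibitem[ST94]{ST94} P. Seymour and R. Thomas. Call routing and the ratcatcher. \emph{Combinatorica}, 14(2), 1994.
\bibitem[Tal02]{Tal02} K. Talwar. The single-sink buy-at-bulk LP has constant integrality gap. In \emph{IPCO}, 2002.
\end{thebibliography}
\end{document}
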